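\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\remark}{\noindent\textbf{Remark. }}
\newcommand{\proof}{\noindent\textbf{Proof. }}
\newcommand{\proofof}[1]{\noindent\textbf{Proof of #1. }}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Random walk in a planar log-correlated environment: tightness of resistances and asymptotically zero perturbations}
\author{Claude}
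\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the planar counterpart of Sinai's regime: the reversible random walk on $\Z^2$ whose potential is the Gaussian free field, or a more general log-correlated field. We prove that suitably normalized effective resistances across rectangles are tight at every temperature. It follows that the path of the walk has subsequential scaling limits, and that the logarithm of the resistance from the origin to distance $N$ behaves as the maximum of a Brownian motion up to time $\log N$. We also obtain a necessary and sufficient criterion for recurrence under a vanishing perturbation. The critical radial perturbation has order $r^{-1}(\log\log\log r/\log r)^{1/2}$ at distance $r$, and we find the sharp constant.
\end{abstract}

\section{Introduction}

This paper concerns recurrence, transience and scaling for a random walk in a critical random environment in the plane. On the half-line, the critical case of the random walk in random environment (RWRE) is Sinai's regime \cite{solomon,sinai}, in which the potential is a mean-zero random walk. Menshikov and Wade \cite{mw1} asked how large a vanishing perturbation must be to change the type of this walk. They found a threshold of order $n^{-1/2}(\log\log n)^{1/2}$ at distance $n$, against $n^{-1}$ for the simple random walk; see also \cite{mw2}. Their analysis rests on an explicit Lyapunov function, which is the effective resistance from the origin, written as a sum of resistances in series.

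In the plane there is no such formula. The natural counterpart of Sinai's potential is the Gaussian free field (GFF), whose gradient is white noise projected onto gradient fields. On the line the same recipe gives a Gaussian random walk. For the physical background see \cite{cld}. Potentials growing like a power were treated by Durrett \cite{durrett} and Tanaka \cite{tanaka}. A log-correlated potential is more delicate, because all scales contribute equally to the resistance of a box.

Biskup, Ding and Goswami \cite{bdg} proved that the walk in the GFF potential is recurrent and that resistances at scale $N$ are $N^{o(1)}$. They also showed that the logarithm of the resistance from the origin to distance $N$ has order $(\log N)^{1/2}$, up to powers of $\log\log N$. Their crossing estimates lose a factor that grows with $N$. To take a scaling limit one needs to know that the resistance across a box has order one. Ding and Wang \cite{dw} established tightness for a regularized version of the GFF, at sufficiently high temperature. To our knowledge the question has remained open at lower temperatures.

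Our main result, Theorem \ref{tight}, proves tightness at all temperatures, for a class of potentials that contains the lattice GFF. We then show that the planar walk is governed by a one-dimensional Sinai potential in the variable $\log r$. This gives a complete answer, for this planar model, to the question of \cite{mw1}.

The proof is an induction on scales with two ingredients. The first is a deterministic substitute for the Russo--Seymour--Welsh theory used in \cite{bdg}. A long path either crosses a square with room to spare or oscillates many times, and oscillating paths conduct badly. A dichotomy of this kind goes back to Bollob\'as and Riordan \cite{br}. The version here needs no correlation inequality. The second ingredient is a variance bound that is only logarithmic in the constant of the induction. It combines hole filling \cite{widman} with hypercontractivity and averaging over translations, as in \cite{talagrand,bks,chatterjee,mrv}. The idea of playing a variance bound against crossing quantiles comes from work on Liouville first passage percolation \cite{dddf}.

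We now define the model. Write $|\cdot|$ for the Euclidean norm and $B(z,r)$ for a closed disc. Let $V_0,V_1,\ldots$ be independent centred Gaussian fields on $\Z^2$, defined on a probability space $(\Omega,\mathcal F,\bbP)$. We assume that for some $\Lambda<\infty$ and all $k,x,y$:
\begin{itemize}
\item[(A1)] the law of $V_k$ is invariant under translations of $\Z^2$ and under rotation through a right angle;
\item[(A2)] $\bbE[V_k(x)V_k(y)]=0$ if $|x-y|\ge 2^k$;
\item[(A3)] $\Var[V_k(x)]\le\Lambda$ and $\Var[V_k(x)-V_k(y)]\le\Lambda 4^{-k}|x-y|^2$.
\end{itemize}
There is no smallness condition on $\Lambda$. Set
\begin{equation}\label{defV}
V(x):=\sum_{k\ge0}\bigl(V_k(x)-V_k(0)\bigr),\qquad S_k:=-\sum_{j=0}^kV_j(0).
\end{equation}
The series converges a.s.\ by (A3). For some results we also assume that
\begin{itemize}
\item[(A4)] $\Var[V(x)]=2\sigma^2\log|x|+O(1)$ as $|x|\to\infty$, for some $\sigma>0$.
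\end{itemize}
The main example is $V=\beta h$, where $\beta>0$ is the inverse temperature and $h$ is the GFF pinned at the origin. Thus $h(0)=0$ and $\Var[h(x)-h(y)]=2\mathfrak a(x-y)$, where $\mathfrak a$ is the potential kernel of the simple random walk. By Lemma \ref{gff} below, this field satisfies (A1)--(A4) with $\sigma^2=2\beta^2/\pi$. It is the model of \cite{bdg}, whose parameter $\gamma$ is $\beta/2$.

The perturbation is a deterministic function $U:\Z^2\to\R$ whose gradient is asymptotically zero, in the sense that
\begin{equation}\label{Ucon}
\sup_{|x-y|=1}(1+|x|)\,|U(x)-U(y)|<\infty .
\end{equation}
The edge $e=\{x,y\}$ is given conductance
\[
w_e:=\exp\Bigl(-\tfrac12(V+U)(x)-\tfrac12(V+U)(y)\Bigr).
\]
For a given environment $\omega$, the walk $(X_t)$ starts at $0$ and jumps along an incident edge chosen with probability proportional to its conductance. We write $P$ for its quenched law. When $U\equiv0$ the transition probabilities form a stationary random field.

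\section{Main results}

We begin with the unperturbed walk. Let $D$ be a rectangle with integer corners and sides parallel to the axes. Write $R(D)$ for the effective resistance, inside $D$, between its left and right sides. Write $\bar V(D)$ for the mean of $V$ over $D\cap\Z^2$.

\begin{theorem}\label{tight}
Suppose that (A1)--(A3) hold and $U\equiv0$. For each $a\ge1$ there are constants $c,C\in(0,\infty)$, depending only on $a$ and $\Lambda$, such that
\[
\bbP\bigl[\,|\log R(D)-\bar V(D)|>t\,\bigr]\le C\exp(-ct^2/\log t)
\]
for all $t\ge2$ and all $D$ whose side lengths have ratio in $[1/a,a]$.
\end{theorem}

\remark In particular $R(D)e^{-\bar V(D)}$ and its reciprocal have moments of all orders, bounded uniformly in the size of $D$, for the GFF at every $\beta>0$.\medskip

Let $X^{(N)}$ be the path of the walk up to its exit from $B(0,N)$, interpolated linearly and scaled by $1/N$. We regard it as a curve modulo increasing reparametrization, with the uniform metric.

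\begin{theorem}\label{curves}
Suppose that (A1)--(A3) hold and $U\equiv0$. Then the annealed laws of $X^{(N)}$, $N\in\{1,2,\ldots\}$, are tight. Hence the quenched laws form a tight family of random probability measures.
\end{theorem}

\remark We do not prove that the subsequential limit is unique, and we do not treat the time parametrization.\medskip

Let $R_N$ be the effective resistance between $0$ and the complement of $B(0,N)$. As in \cite{mw1}, $\log_k$ denotes the $k$-fold iterated logarithm.

\begin{theorem}\label{growth}
Suppose that (A1)--(A4) hold and $U\equiv0$. On an extension of the probability space there is a standard Brownian motion $\cB$ such that, a.s.,
\[
\log R_N=\sigma\max_{0\le t\le\log N}\cB_t+O(\log_2N).
\]
In particular $\log R_N/(\sigma\sqrt{\log N})$ converges in law to $|\cB_1|$, and
\[
\limsup_{N\to\infty}\frac{\log R_N}{(2\log N\log_3N)^{1/2}}=\sigma\quad\text{a.s.}
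\]
\end{theorem}

We turn to perturbations, starting with a radial force. Positive values of $\chi$ push the walk outwards.

\begin{theorem}\label{radial}
Suppose that (A1)--(A4) hold. Let $U(x)=-\int_0^{|x|}\chi(r)\,\ud r$, where $\chi$ is bounded and measurable and $r\chi(r)\to0$. Let $c_{\rm crit}:=\sigma2^{-1/2}$.
\begin{itemize}
\item[(i)] If $\chi(r)\le c_{\rm crit}\,r^{-1}(\log_3r/\log r)^{1/2}$ for all large $r$, then the walk is null-recurrent for a.e.~$\omega$.
\item[(ii)] If $\chi(r)\ge c\,r^{-1}(\log_3r/\log r)^{1/2}$ for some $c>c_{\rm crit}$ and all large $r$, then the walk is transient for a.e.~$\omega$.
\end{itemize}
\end{theorem}

\remark For the planar simple random walk the threshold is $1/(r\log r)$. So the random environment is again the more stable of the two, as on the half-line. The constant $c_{\rm crit}$ has the same form as in \cite[Theorem 6]{mw1}.\medskip

Theorem \ref{radial} is a special case of an integral test. Let $e_1=(1,0)$, and for a positive nondecreasing function $\varphi$ put
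\[
I(\varphi):=\int_1^\infty t^{-1}\varphi(t)e^{-\varphi(t)^2/2}\,\ud t .
\]

\begin{theorem}\label{test}
Suppose that (A1)--(A4) and (\ref{Ucon}) hold. Let $\varphi$ be positive and nondecreasing, and set $\Delta(r):=U(re_1)+\sigma(\log r)^{1/2}\varphi(\log r)$ for integers $r\ge3$.
\begin{itemize}
\item[(i)] If $I(\varphi)=\infty$ and $\Delta$ is bounded below, then the walk is recurrent for a.e.~$\omega$.
\item[(ii)] If $I(\varphi)<\infty$ and $\Delta$ is bounded above, then the walk is transient for a.e.~$\omega$.
\end{itemize}
\end{theorem}

The last result covers every perturbation satisfying (\ref{Ucon}), however it oscillates.

\begin{theorem}\label{crit}
Suppose that (A1)--(A3) and (\ref{Ucon}) hold. The series
\begin{equation}\label{series}
\sum_{k\ge0}\exp\bigl(S_k+U(2^ke_1)\bigr)
\end{equation}
either diverges a.s.\ or converges a.s. In the first case the walk is recurrent for a.e.~$\omega$, and in the second it is transient for a.e.~$\omega$.
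\end{theorem}

\remark The partial sums of (\ref{series}) are the Lyapunov function of a walk on $\Z^+$ with potential $S_k+U(2^ke_1)$. Thus the planar walk has the same type as a perturbed Sinai walk with one site for each dyadic annulus.

\section{Proofs of main results}

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\Lambda$. We first check that the GFF belongs to our class. The construction is a variant of that of Bauerschmidt \cite{bauer}.

\begin{lemma}\label{gff}
For every $\beta>0$, the field $\beta h$ has the law of a field (\ref{defV}) satisfying (A1)--(A4), with $\sigma^2=2\beta^2/\pi$.
\end{lemma}

\proof For $p\in[-\pi,\pi]^2$ let $\lambda=\frac12(\sin^2\frac{p_1}2+\sin^2\frac{p_2}2)$, and write $\lambda=\sin^2\theta$. Then
\[
q_k:=\prod_{i=0}^{k-1}\cos^2(2^i\theta)=\frac{\sin^2(2^k\theta)}{4^k\lambda}
\]
is a polynomial in $\lambda$ of degree $2^k-1$, equal to $1$ at $\lambda=0$. So $P_k:=(q_k^2-q_{k+1}^2)/\lambda$ is a polynomial of degree less than $2^{k+2}$. Moreover $\sum_kP_k=1/\lambda$ for $\lambda>0$, and
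\[
0\le P_k\le2\cdot4^kq_k^3\le2\cdot4^k\min\{1,(4^k\lambda)^{-3}\}.
\]
Take $V_0=V_1=0$, and let $V_{k+2}$ have spectral measure $\frac12\beta^2P_k\,\ud p/(2\pi)^2$. Condition (A1) is clear, and the degree bound gives (A2). Since $\lambda\asymp|p|^2$, the integrals of $P_k$ and $4^k|p|^2P_k$ are bounded, which gives (A3). Finally,
\[
\Var[V(x)-V(y)]=2\beta^2\int\frac{1-\cos p\cdot(x-y)}{2\lambda}\,\frac{\ud p}{(2\pi)^2}=2\beta^2\mathfrak a(x-y),
\]
and $\mathfrak a(x)=\frac2\pi\log|x|+O(1)$. \done

We identify each edge with its midpoint, and with the edge of the dual lattice $\Z^2+(\frac12,\frac12)$ that crosses it. For $e=\{x,y\}$ put
\[
g_k(e):=\tfrac12(V_k(x)+V_k(y)),\qquad g_{\le n}:=g_0+\cdots+g_n .
\]
The field $g_k$ satisfies (A1). Its values at distance at least $2^{k+1}$ are uncorrelated, and it satisfies (A3) with a larger constant. The field $-g_k$ has the same properties relative to the dual lattice. Therefore the estimates below for primal paths with weights $e^{-g_{\le n}}$ also hold for dual paths with weights $e^{g_{\le n}}$.

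Write $\|\cdot\|_\psi$ for the sub-Gaussian norm. The inequalities of Dudley and Borell give, for $r\ge1$,
\begin{equation}\label{G1}
\|\osc_{B(x,r)}V_k\|_\psi+\|\osc_{B(x,r)}g_k\|_\psi\le Cr2^{-k}.
\end{equation}
A union bound then gives $\bbE\max_{B(0,2^{n+3})}|g_k|\le C(n-k+1)^{1/2}$ for $k\le n$. By Borell's inequality again, for $1\le j\le n+1$ and $t\ge0$,
\begin{equation}\label{G2}
\bbP\Bigl[\max_{B(0,2^{n+3})}|g_{n-j+1}+\cdots+g_n|>Cj^{3/2}+t\Bigr]\le2e^{-ct^2/j}.
\end{equation}

Next we recall the modulus of a path family; see \cite{duffin} and \cite[Chapter 2]{lp}. Paths are self-avoiding, and are viewed either as curves or as sets of edges. For positive edge weights $w$ and a family $\Gamma$ of paths, call $\rho\ge0$ \emph{admissible} if $\sum_{e\in\gamma}\rho_e\ge1$ for all $\gamma\in\Gamma$. Set
\[
\Mod_w\Gamma:=\inf\Bigl\{\sum_ew_e\rho_e^2:\rho\text{ admissible}\Bigr\}.
\]
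The modulus of the paths joining two terminals of a network is the effective conductance between them. We use four further properties.
\begin{itemize}
\item[(M1)] If each path in $\Gamma$ contains a member of $\Gamma_1\cup\cdots\cup\Gamma_l$, then $\Mod_w\Gamma\le\sum_i\Mod_w\Gamma_i$.
\item[(M2)] If each path in $\Gamma$ contains $A$ edge-disjoint members of $\Gamma'$, then $\Mod_w\Gamma\le A^{-2}\Mod_w\Gamma'$.
\item[(M3)] If each path in $\Gamma$ contains a member of every $\Gamma_i$, and the $\Gamma_i$ use disjoint sets of edges, then $1/\Mod_w\Gamma\ge\sum_i1/\Mod_w\Gamma_i$.
\item[(M4)] For a function $f$ on the vertices, let $\Pi_t$ be the set of edges with $f>t$ at exactly one end. Suppose that $\Pi_t$ contains a member of a family $\Gamma^*$ of dual paths for almost every $t$ in a set $J\subset\R$. Then
\[
|J|^2\le\Mod_{1/w}(\Gamma^*)\sum_ew_e|\nabla_ef|^2,
\]
where the sum is over the edges used by $\Gamma^*$.
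\end{itemize}
For (M1)--(M3) take, respectively, a maximum, a multiple and a convex combination of admissible functions. For (M4), integrate $\sum_{e\in\Pi_t}\rho_e\ge1$ over $J$ to get $|J|\le\sum_e\rho_e|\nabla_ef|$, and apply the Cauchy--Schwarz inequality.

For $z\in\Z^2$, let $\Gamma_n(z)$ and $\Gamma^*_n(z)$ be the families of primal and dual paths in $B(z,4\cdot2^n)$ with diameter at least $2^n$. Define
\[
W_n(z):=\Mod_{\exp(-g_{\le n})}\Gamma_n(z)+\Mod_{\exp(g_{\le n})}\Gamma_n^*(z),\qquad W_n:=W_n(0).
\]
By following a path until it has moved distance $2^k$, we obtain a covering property:
\begin{itemize}
\item[(C)] A path of diameter at least $2^{k+1}$ with a vertex in $B(z,2^k)$ contains a member of $\Gamma_k(z)\cup\Gamma_k^*(z)$.
\end{itemize}
For $x\in\Z^2$ define
\[
Z_k(x):=\{z\in2^k\Z^2:15\cdot2^k\le|z-x|\le33\cdot2^k\},\qquad\zeta_k(x):=\sum_{z\in Z_k(x)}W_k(z).
\]
The set $Z_k(x)$ has fewer than $5000$ points. The variable $\zeta_k(x)$ depends only on $g_0,\ldots,g_k$ in the annulus
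\[
A_k(x):=\{y:11\cdot2^k\le|y-x|\le37\cdot2^k\}.
\]
Hence the $\zeta_k(x)$ with $k$ of a given parity are independent. Property (C) applies, with some $z\in Z_k(x)$, to any path of diameter at least $2^{k+1}$ that has a vertex at distance between $16\cdot2^k$ and $32\cdot2^k$ from $x$.

All the theorems will follow from the next estimate.

\begin{proposition}\label{main}
For all $n\ge0$ and $t\ge2$, $\bbP[\log W_n>t]\le C\exp(-ct^2/\log t)$.
\end{proposition}

Let $\eps_0>0$ be a small absolute constant, to be fixed by Lemmas \ref{peierls} and \ref{spread}. For $m\ge0$, our induction hypothesis is
\[
H(n,m):\qquad\bbP[W_k>e^m]\le\eps_0\quad\text{for all }0\le k<n.
\]
Until the proposition is proved, we write $N=2^n$ and use the conductances $w=\exp(-g_{\le n})$. No constant will depend on $n$ or $m$. Let $\widetilde W_n$ be defined like $W_n$, but with paths of diameter at least $N/10$, so that $\widetilde W_n\ge W_n$.

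\begin{lemma}\label{peierls}
If $H(n,m)$ holds, then for $1\le j\le n$ and $t\ge0$,
\[
\bbP[\log\widetilde W_n>m+Cj^{3/2}+t]\le C\exp(-c2^j)+2\exp(-ct^2/j).
\]
\end{lemma}

\proof We may assume $j\ge5$. Put $k=n-j$ and tile the plane by square cells of side $2^k$ centred on $2^k\Z^2$. Call the cell at $z$ bad if $W_k(z)>e^m$. Any $l$ distinct cells include at least $l/361$ whose states are independent.

A path of diameter at least $N/10$ visits a chain of $l=\lceil2^j/20\rceil$ distinct cells, in which consecutive cells share at least a corner. The probability that some such chain meeting $B(0,4N)$ is entirely bad is at most $C4^j8^l\eps_0^{l/361}$. This is at most $C\exp(-c2^j)$ if $\eps_0\le16^{-361}$.

If there is no such chain, every path counted in $\widetilde W_n$ has a vertex in a cell that is not bad. Then (C) and (M1) give
\[
\widetilde W_n\le C4^je^m\exp\Bigl(\max_{B(0,8N)}|g_{k+1}+\cdots+g_n|\Bigr),
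\]
and (\ref{G2}) completes the proof. \done

The next lemma is the deterministic dichotomy mentioned in the introduction.

\begin{lemma}\label{curve}
Let $0<\delta\le10^{-3}$ and $A=\lfloor1/(4\delta)\rfloor$. A continuous planar curve of diameter at least $N$ has one of the following properties.
\begin{itemize}
\item[(a)] Some initial segment has diameter $d\in[N/2,N]$, and has width at most $d-\delta N$ in the direction perpendicular to a chord of length $d$.
\item[(b)] There are $A$ disjoint time intervals on each of which the curve has diameter at least $N/6$.
\end{itemize}
\end{lemma}

\proof Suppose that (a) fails. For $0\le i\le A$, let $t_i$ be the first time at which the diameter reaches $d_i:=N/2+2i\delta N$.

Fix $i\ge1$. Among the points visited by time $t_i$, choose $p,q$ with $|p-q|=d_i$. Since (a) fails, we can also choose $p',q'$ such that the component of $p'-q'$ perpendicular to $p-q$ has length greater than $d_i-\delta N$. Both chords are longer than $d_{i-1}$. So each has an endpoint, say $p$ and $p'$, visited during $(t_{i-1},t_i]$.

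We have $d_i-\delta N\ge(1-2\delta)d_i$ and $|p'-q'|\le d_i$. Hence the component of $p'-q'$ parallel to $p-q$ has length at most $2\sqrt\delta\,d_i$, and
\[
|(p-q)-(p'-q')|^2\ge\bigl((1-2\sqrt\delta)^2+(1-2\delta)^2\bigr)d_i^2\ge(4d_i/3)^2.
\]
Since $|q-q'|\le d_i$, it follows that $|p-p'|\ge d_i/3\ge N/6$. \done

Case (a) leads us to squares of arbitrary orientation. Take $n\ge20$. A \emph{regular square} is a closed square $Q$ with side length in $[N/4,N]$ whose centre is the midpoint of an edge. We require that its boundary contains no vertex, and its corners lie on no edge, of either lattice. One pair of opposite sides is labelled left and right, and the other top and bottom.

Form a planar network from the parts of the edges lying in $Q$, each with its full conductance $w_e$. Wire the left side and the right side to make two terminals, and let $\cC(Q)$ be the effective conductance between them. Let $f$ be the potential with values $1$ and $0$ at the terminals. Put
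\[
\mu^Q_e:=w_e|\nabla_ef|^2/\cC(Q),
\]
with $\mu^Q_e=0$ for edges outside the network. Then $\mu^Q$ is a probability measure on edges, and
\begin{equation}\label{deriv}
\frac{\partial\log\cC(Q)}{\partial g_{\le n}(e)}=-\mu_e^Q .
\end{equation}
We use two standard facts. First, the current is a positive combination of left--right paths along which $f$ decreases; we call these \emph{flow lines}. Second, for all but finitely many $t\in(0,1)$, the maximum principle shows that $\Pi_t$ is a minimal cut between the terminals. By planar duality it is then a dual path from the top of $Q$ to the bottom.

\begin{lemma}\label{mean}
For every regular square $Q$, $\bbE\log\cC(Q)\le C$.
\end{lemma}

\proof Write $\cC(Q;u)$ for the conductance when the weights are $e^{-u}$, and put $g=g_{\le n}$. Let $\Gamma^*$ be the family of dual top--bottom crossings inside $Q$. Each of them meets every flow line. So the absolute value of the unit current is admissible for $\Gamma^*$, and
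\[
\Mod_{1/w}\Gamma^*\le1/\cC(Q).
\]
The rotation $\vartheta$ through a right angle about the centre of $Q$ preserves $Q$ and exchanges the two lattices. Hence $\Mod_{1/w}\Gamma^*=\cC(Q;-g\circ\vartheta)$. Now $\vartheta$ is a rotation about the origin followed by a translation by a vector in $\Z^2+(\frac12,\frac12)$. By (A1), $-g\circ\vartheta$ therefore has the law of $g':=g(\cdot+(\frac12,\frac12))$. Thus
\begin{equation}\label{dual}
\bbE\log\cC(Q;g)+\bbE\log\cC(Q;g')\le0.
\end{equation}

It remains to compare the two terms. Let $Y$ be an independent centred Gaussian field with $\Var[Y(e)]\le v$ for all $e$. Use the optimal potential for $g$ in Dirichlet's principle, and the optimal flow for $g$ in Thomson's principle. Jensen's inequality then gives
\begin{equation}\label{jensen}
|\bbE\log\cC(Q;g+Y)-\bbE\log\cC(Q;g)|\le v/2,
\end{equation}
and the same holds for $g'$. With $g_k':=g_k(\cdot+(\frac12,\frac12))$, define
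\[
Y^\pm:=\tfrac12\sum_{k\le n}\Bigl(2^{-k/2}(g_k+g_k')\pm2^{k/2}(g_k-g_k')\Bigr).
\]
Since $\Var[g_k(e)-g_k'(e)]\le C4^{-k}$, we have $\Var[Y^\pm(e)]\le C$. Expanding the covariances gives
\[
\Cov[Y^+]-\Cov[Y^-]=\Cov[g]-\Cov[g'].
\]
So $g$ plus an independent copy of $Y^-$ has the same law as $g'$ plus an independent copy of $Y^+$. By (\ref{jensen}), the two terms in (\ref{dual}) differ by at most $C$. \done

We now show that the energy does not concentrate on small discs.

\begin{lemma}\label{spread}
Suppose that $H(n,m)$ holds. For every regular square $Q$, and for $k=n-j$ with $0\le j\le n$,
\[
\bbE\max_{x\in2^k\Z^2}\mu^Q\bigl(B(x,10\cdot2^k)\bigr)\le C\exp(-ce^{-m}j).
\]
\end{lemma}

\proof We may assume $j\ge20$. Fix $x$ and write $B_i:=B(x,10\cdot2^i)$. Consider the scales $i=k,k+2,\ldots$ with $i\le n-10$. Their number $l$ is at least $j/4$.

For such an $i$, let $M_i$ be the $w$-modulus of $\bigcup_{z\in Z_i(x)}\Gamma_i(z)$, and let $M_i^*$ be the $1/w$-modulus of $\bigcup_{z\in Z_i(x)}\Gamma_i^*(z)$. We claim that
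\begin{equation}\label{hole}
\mu^Q(B_i)\le(M_iM_i^*)^{1/2}\,\mu^Q(B_{i+2}\setminus B_i).
\end{equation}
Put $\cE(S):=\sum_{e\in S}w_e|\nabla_ef|^2$, and let $\iota_e:=w_e|\nabla_ef|$ be the current through $e$. Flow lines and the dual paths $\Pi_t$ have diameter at least $N/4-3$. So those that use an edge of $B_i$ must leave $B_{i+2}$. By (C), each of them contains a member of the corresponding family above.

Let $J$ be the set of levels $t$ for which $\Pi_t$ uses an edge of $B_i$. By (M4),
\[
|J|^2\le M_i^*\,\cE(A_i(x)).
\]
Let $\Phi$ be the total weight of the flow lines that use an edge of $B_i$. For any $\rho$ admissible for $M_i$ we have $\Phi\le\sum_{e\in A_i(x)}\rho_e\iota_e$, and so
\[
\Phi^2\le M_i\,\cE(A_i(x)).
\]
Each flow line crosses each level once. Therefore
\[
\cE(B_i)=\int_J\sum_{e\in B_i\cap\Pi_t}\iota_e\,\ud t\le|J|\,\Phi .
\]
Since $A_i(x)\subset B_{i+2}\setminus B_i$, this proves (\ref{hole}).

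Let $O_i$ be the oscillation of $g_{i+1}+\cdots+g_n$ on $B_{i+2}$. By (M1),
\[
(M_iM_i^*)^{1/2}\le e^{O_i/2}\zeta_i(x).
\]
The events $\{\zeta_i(x)>5000e^m\}$ are independent, and each has probability at most $5000\eps_0$. The probability that at least $l/4$ of them occur is at most $2^l(5000\eps_0)^{l/4}$. This is at most $16^{-j}$ for small $\eps_0$.

Next, $\sum_iO_i\le\sum_{a=k+1}^nG_a$, where $G_a:=\sum_{i<a}\osc_{B_{i+2}}g_a$. The $G_a$ are independent, and $\|G_a\|_\psi\le C$ by (\ref{G1}). So there is a constant $C'$ with $\bbP[\sum_iO_i>C'j]\le16^{-j}$. If $\sum_iO_i\le C'j$, then at most $l/4$ of the $O_i$ exceed $16C'$.

Thus, outside an event of probability $2\cdot16^{-j}$, at least $j/8$ of our scales satisfy $(M_iM_i^*)^{1/2}\le Ce^m$. At each of these, (\ref{hole}) gives
\[
\mu^Q(B_i)\le(1-ce^{-m})\,\mu^Q(B_{i+2}).
\]
Hence $\mu^Q(B_k)\le\exp(-ce^{-m}j)$. At most $C4^j$ of the discs in the statement can carry mass, so a union bound finishes the proof. \done

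For $\delta$ as in Lemma \ref{curve}, let $T:=\Z^2\cap B(0,\delta N/10)$ and
\[
F_Q:=\frac1{|T|}\sum_{z\in T}\log\cC(Q+z).
\]
We write $C_\delta$ for constants that may also depend on $\delta$.

\begin{lemma}\label{variance}
If $H(n,m)$ holds, then $\Var[F_Q]\le C_\delta(1+m)$ for every regular square $Q$.
\end{lemma}

\proof Put $g=g_{\le n}$ and $\bar\mu:=|T|^{-1}\sum_{z\in T}\mu^{Q+z}$. Let $g^{(s)}:=sg+(1-s^2)^{1/2}\hat g$, where $\hat g$ is an independent copy of $g$. By (\ref{deriv}) and the Gaussian covariance formula \cite{chatterjee},
\[
\Var[F_Q]=\sum_{k=0}^n\int_0^1\sum_{e,e'}\bbE[g_k(e)g_k(e')]\;\bbE\bigl[\bar\mu_e(g)\bar\mu_{e'}(g^{(s)})\bigr]\,\ud s .
\]
Fix $k=n-j$. For $x\in2^k\Z^2$ let $\phi_x:=\bar\mu(B(x,10\cdot2^k))$. Then $0\le\phi_x\le1$ and $\sum_x\phi_x\le C$. Any two edges at which $g_k$ is correlated lie in a common disc of this form. So the $k$th term is at most $CT_j$, where
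\[
T_j:=\int_0^1\sum_x\bbE\bigl[\phi_x(g)\phi_x(g^{(s)})\bigr]\,\ud s .
\]

We bound $T_j$ in two ways. First, Lemma \ref{spread} gives
\[
T_j\le C\,\bbE\max_x\phi_x\le C\exp(-ce^{-m}j).
\]
Second, by stationarity,
\[
\bbE\phi_x=\frac1{|T|}\sum_{z\in T}\bbE\,\mu^Q\bigl(B(x-z,10\cdot2^k)\bigr)\le\frac{C4^k}{|T|}\le C_\delta4^{-j}.
\]
This is at most $2^{-j}$ once $j\ge C_\delta$. For such $j$, Gaussian hypercontractivity gives
\[
\bbE\bigl[\phi_x(g)\phi_x(g^{(s)})\bigr]\le\|\phi_x\|_{1+s}^2\le(\bbE\phi_x)^{2/(1+s)}\le2^{-j(1-s)/2}\,\bbE\phi_x .
\]
Summing over $x$ and integrating, we get $T_j\le C/j$.

Use the first bound for $j<C_\delta$ and for $j>e^{2m}$, and the second for the remaining $j$. This gives $\sum_jT_j\le C_\delta+Cm$. \done

\proofof{Proposition \ref{main}} Suppose that $H(n,m)$ holds, with $n$ large. By Lemma \ref{peierls} with suitable fixed $j$ and $t$, there is a constant $C_1$ such that
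\begin{equation}\label{boost}
\bbP[\widetilde W_n>C_1e^m]\le\eps_0/4 .
\end{equation}
Now fix $\delta\le10^{-3}$ so small that $A=\lfloor1/(4\delta)\rfloor$ satisfies $C_1A^{-2}\le1/4$. This choice does not depend on $m$.

Apply Lemma \ref{curve} to a path in $\Gamma_n(0)$. In case (a), an initial segment lies in a rectangle with sides $d$ and $d-\delta N$, and touches both short sides. Consider the concentric, parallel square of side $d-\delta N/2$. The segment extends a distance $\delta N/4$ beyond the lines of its left and right sides. It also stays between the lines of the top and bottom, at distance at least $\delta N/4$ from each. So it crosses every sufficiently close square from left to right.

Take a fine net of centres, sizes and orientations. For $n\ge n_0(\delta)$ this gives a deterministic set $\mathcal Q$ of at most $C_\delta$ regular squares with the following property. For each path in case (a) there is $Q\in\mathcal Q$ such that the path crosses $Q+z$ from left to right for every $z\in T$. The paths associated with a given $Q$ have modulus at most
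\[
\min_{z\in T}\cC(Q+z)\le e^{F_Q}.
\]

In case (b), discard the partial edges at the ends of the $A$ time intervals. The path is then seen to contain $A$ edge-disjoint paths of diameter at least $N/6-2\ge N/10$. By (M1) and (M2),
\begin{equation}\label{rsw}
\Mod_w\Gamma_n(0)\le\sum_{Q\in\mathcal Q}e^{F_Q}+A^{-2}\widetilde W_n .
\end{equation}
By Lemmas \ref{mean} and \ref{variance} and Chebyshev's inequality, the sum over $\mathcal Q$ is at most $\exp(C_\delta\sqrt{1+m})$ with probability at least $1-\eps_0/4$. This bound is at most $e^m/4$ for all $m\ge m_0$, where $m_0$ depends only on $\Lambda$.

The same argument applies to $\Gamma_n^*(0)$. Together with (\ref{boost}) and (\ref{rsw}), this gives $\bbP[W_n>e^m]\le\eps_0$. Thus there are $m_0$ and $n_1$, depending only on $\Lambda$, such that $H(n,m)$ implies $H(n+1,m)$ whenever $m\ge m_0$ and $n\ge n_1$.

Taking $\rho\equiv1$ gives the crude bound
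\begin{equation}\label{crude}
W_n\le C4^n\exp\Bigl(\max_{B(0,4N)}|g_{\le n}|\Bigr).
\end{equation}
So we can fix $m\ge m_0$, depending only on $\Lambda$, such that $H(n_1,m)$ holds. By induction, $H(n,m)$ holds for all $n$.

Finally, for large $t$ choose $j$ with $t^2\le2^j<2t^2$. If $j\le n$, Lemma \ref{peierls} gives the stated tail bound. If $j>n$, it follows from (\ref{crude}) and (\ref{G2}). \done

From now on $w$ denotes the conductances of the introduction.\medskip

\proofof{Theorem \ref{tight}} Constants may now depend on $a$. If the shorter side of $D$ has length $1$, the claim follows from (\ref{G1}). Otherwise choose $n$ so that this length lies in $[2^{n+1},2^{n+2})$.

The mean of $V_k$ over $D$ has variance at most $C4^{k-n}$ for $k\le n$, by (A2) and (A3). With (\ref{G1}) for $k>n$, this shows that
\[
\bigl|\log(1/w_e)-g_{\le n}(e)-\bar V(D)\bigr|\le E
\]
for all edges within distance $2^{n+3}$ of $D$, where $\|E\|_\psi\le C$.

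Let $Z$ be the set of points of $2^n\Z^2$ within distance $2^{n+1}$ of $D$, so that $|Z|\le C$. The conductance $1/R(D)$ is the modulus of the left--right crossings. By (M4), $R(D)$ is at most the $1/w$-modulus of the dual top--bottom crossings. Hence (C) and (M1) give
\[
\bigl|\log R(D)-\bar V(D)\bigr|\le E+\log\sum_{z\in Z}W_n(z).
\]
Proposition \ref{main} completes the proof. \done

\proofof{Theorem \ref{curves}} A set of curves in a bounded region is relatively compact if, for each $\eps>0$, its members can be cut into a bounded number of pieces of diameter at most $\eps$; see \cite[Section 2]{ab}. So fix $\eps\in(0,1/4)$ and put $r=\eps N$. It suffices to show that the number of successive displacements of size $4r$ before the exit from $D:=B(0,N)$ is tight as $N\to\infty$.

Cover $D$ by $O(\eps^{-2})$ discs of radius $r$ with centres in $D$. Let $K=B(x,r)$ be one of them, and let $L$ be the complement of $B(x,2r)$. Count the times before the exit from $D$ at which the walk is in $K$ and then reaches $L$ before returning to $K$. Each displacement of size $4r$ contributes such a time for one of the discs.

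Let $u(y)$ be the quenched mean of this count for the walk started at $y$, and let $M=\max u$. The function $u$ vanishes outside $D$. On $D$ it satisfies
\[
\sum_{y'}w_{\{y,y'\}}\bigl(u(y)-u(y')\bigr)=\nu(y),
\]
where $\nu$ is the equilibrium measure of $K$ relative to $L$. This measure is supported on $K$, and its total mass is the effective conductance $\cC_{KL}$ between $K$ and $L$. Hence
\[
\sum_ew_e|\nabla_eu|^2\le M\cC_{KL}.
\]

At most one time is counted before the first visit to $L$. So if $M>1$, there is $b\in L$ with $u(b)\ge M-1$. For $0<t<M-1$, the component of $\{u>t\}$ containing $b$ must meet $K$, by the maximum principle. Its outer boundary therefore contains a dual path of diameter at least $r$ in $B(0,3N)$. Let $M^*$ be the $1/w$-modulus of all such paths. By (M4), $(M-1)^2\le M\cC_{KL}M^*$, and so
\[
M\le2+\cC_{KL}M^* .
\]

Choose $k$ with $2^{k+2}\le r<2^{k+3}$. By (C) and (M1),
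\[
\cC_{KL}M^*\le\exp\Bigl(\sum_{j>k}\osc_{B(0,5N)}g_j\Bigr)\Bigl(\sum_{z\in2^k\Z^2\cap B(0,4N)}W_k(z)\Bigr)^2 .
\]
For fixed $\eps$ the right side is tight, by (\ref{G1}) and Proposition \ref{main}. Markov's inequality under $P$ now gives the annealed statement. The quenched statement follows, because a family of random probability measures is tight when its mean measures are. \done

The remaining theorems rest on a comparison with resistances in series. Put
\[
a_k:=\exp\bigl(S_k+U(2^ke_1)\bigr),\qquad\mathcal F_k:=\sigma(V_0(0),\ldots,V_k(0)).
\]
Constants may now depend on the supremum in (\ref{Ucon}).

\begin{lemma}\label{ser}
There are positive random variables $\Xi_k$, with $\Xi_k$ independent of $\mathcal F_k$ and $\bbE\,\Xi_k\le C$, and an a.s.\ finite random variable $C_\omega$, such that for all $N\ge1$,
\begin{equation}\label{sandwich}
\frac12\sum_{k:\,2^{k+6}\le N}\frac{a_k}{\Xi_k}\le R_N\le C_\omega+\sum_{k:\,2^k\le N}a_k\Xi_k .
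\end{equation}
\end{lemma}

\proof Let $O_k:=\sum_{j>k}\osc_{B(0,40\cdot2^k)}V_j$. By (\ref{defV}) and (\ref{Ucon}), there is a constant $C_2$ such that
\[
\bigl|\log(1/w_e)-g_{\le k}(e)-\log a_k\bigr|\le C_2+O_k\qquad\text{for }e\in A_k(0).
\]
Set $\Xi_k:=e^{C_2+O_k}\zeta_k(0)$. By (A2), $O_k$, $\zeta_k(0)$ and $\mathcal F_k$ are mutually independent. The bound on $\bbE\,\Xi_k$ follows from (\ref{G1}) and Proposition \ref{main}. By (M1),
\[
\Mod_w\bigcup_{z\in Z_k(0)}\Gamma_k(z)\le\frac{\Xi_k}{a_k},\qquad\Mod_{1/w}\bigcup_{z\in Z_k(0)}\Gamma^*_k(z)\le a_k\Xi_k .
\]

If $2^{k+6}\le N$, every path from $0$ to the complement of $B(0,N)$ contains a member of the first family, by (C). Applying (M3) to the even and the odd $k$ separately gives the lower bound.

For the upper bound, let $f$ be the potential equal to $1$ at the origin and $0$ outside $B(0,N)$. Its energy is $1/R_N$. For $0<t<1$, the set $\Pi_t$ contains a dual circuit in $B(0,N+1)$ surrounding the origin. The circuits inside $B(0,16)$ have $1/w$-modulus at most $C_\omega:=\sum_{|e|\le16}1/w_e$. Any other circuit has a vertex $y$ with $16\cdot2^k\le|y|\le32\cdot2^k$ for some $k$ with $2^k\le N$, and it has diameter at least $|y|$. By (C) it contains a member of the second family. Now apply (M1) and (M4). \done

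\proofof{Theorem \ref{crit}} Convergence of $\sum a_k$ is a tail event for the independent variables $V_j(0)$, so it has probability $0$ or $1$. The walk is recurrent if and only if $R_N\to\infty$.

Since $a_0,\ldots,a_k$ are $\mathcal F_k$-measurable, for each $L\ge1$ we have
\[
\bbE\sum_ka_k\Xi_k\mathbf 1\{a_0+\cdots+a_k\le L\}\le CL .
\]
So if $\sum a_k<\infty$ a.s., then $\sum a_k\Xi_k<\infty$ a.s. By (\ref{sandwich}), the walk is transient.

Suppose instead that $\sum a_k=\infty$ a.s., and put $a_k':=\min\{a_k,1\}$. Let $Y_L$ be the sum of $a_k'\Xi_k$ over those $k$ with $a_0'+\cdots+a_k'\le L$. As above, $\bbE Y_L\le CL$. By Fatou's lemma, $\liminf_LY_L/L<\infty$ a.s. The Cauchy--Schwarz inequality gives
\[
\sum_ka_k/\Xi_k\ge(L-1)^2/Y_L
\]
for all $L\ge2$, so this sum is infinite a.s. By (\ref{sandwich}), the walk is recurrent. \done

\proofof{Theorem \ref{growth}} By (A2) and (A3), $\Var[V(2^ke_1)]=2\Var[S_k]+O(1)$. So (A4) gives $\Var[S_k]=\sigma^2k\log2+O(1)$. Since $(S_k)$ has independent centred Gaussian increments, we may write $S_k=\sigma\cB_{t_k}$ with $t_k=k\log2+O(1)$. By the Borel--Cantelli lemma, a.s.,
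\begin{equation}\label{embed}
\sup_{k\log2\le t\le(k+1)\log2}|S_k-\sigma\cB_t|=O(\sqrt{\log k}).
\end{equation}
The same lemma shows that a.s.\ $\Xi_k\le k^2$ for all large $k$. Now (\ref{sandwich}) and (\ref{embed}) give the first assertion. The other two follow from the reflection principle and the law of the iterated logarithm. \done

\proofof{Theorem \ref{test}} We use Kolmogorov's test \cite[Sections 1.8 and 4.12]{im}. It states that, for positive nondecreasing $\varphi$, the event that $\cB_t>t^{1/2}\varphi(t)$ for arbitrarily large $t$ has probability $1$ if $I(\varphi)=\infty$, and probability $0$ otherwise. The embedding (\ref{embed}) does not involve $U$.

For (i), we may replace $\varphi$ by $\max\{\varphi,1\}$. Then $\varphi+1/\varphi$ is nondecreasing and $I(\varphi+1/\varphi)=\infty$. So a.s.\ there are arbitrarily large $t$ with
\[
\cB_t>t^{1/2}\bigl(\varphi(t)+1/\varphi(t)\bigr).
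\]
At these times $\varphi(t)\le\log t$ eventually, by the law of the iterated logarithm. For $k=\lfloor t/\log2\rfloor$, (\ref{embed}) and the monotonicity of $\varphi$ give
\[
\log a_k\ge\sigma t^{1/2}/\log t-O(\sqrt{\log t}).
\]
Hence $\sum a_k=\infty$.

For (ii), $\varphi(t)\to\infty$, and we may replace $\varphi(t)$ by $\min\{\varphi(t),\log t\}$ for large $t$. The test applies to $\varphi-1/\varphi$, which is eventually positive and nondecreasing and has a convergent integral. With (\ref{embed}), it shows that a.s.
\[
\log a_k\le-\tfrac12\sigma k^{1/2}/\log k
\]
for all large $k$. Hence $\sum a_k<\infty$. In both cases Theorem \ref{crit} applies. \done

\proofof{Theorem \ref{radial}} Condition (\ref{Ucon}) holds, and $U(x)=o(\log|x|)$. With $t=\log r$, the integral
\[
\int^r s^{-1}(\log_3s/\log s)^{1/2}\,\ud s
\]
is asymptotic to $2(t\log_2t)^{1/2}$, and is at most this quantity plus a constant. In case (i), apply Theorem \ref{test}(i) with $\varphi(t)=(2\log_2t)^{1/2}$ for large $t$. In case (ii), apply Theorem \ref{test}(ii) with $\varphi(t)=((2+\eps)\log_2t)^{1/2}$ for large $t$, where $\eps>0$ is small.

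It remains to exclude positive recurrence in case (i), that is, to show that $\sum_ew_e=\infty$ a.s. By Jensen's inequality,
\[
\log\sum_{|e|\le N}w_e\ge(2-o(1))\log N-\bar V_N,
\]
where $\bar V_N$ is a weighted mean of $V$ over $B(0,N+1)$. This is a centred Gaussian variable with variance $O(\log N)$. So the right side tends to infinity in probability. The left side is nondecreasing in $N$, and therefore tends to infinity a.s. \done

\end{document}
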